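\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\chara}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Vortices of both signs and vortex sheets]{Hydrodynamic limit of the weakly damped Gross-Pitaevskii equation: \\ vortices of both signs and vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

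\begin{abstract}
We consider the Gross-Pitaevskii equation on the torus with $n$ vortices of core size $\e$, where $1\ll n\lesssim|\ln\e|$, and with a damping coefficient that may be as small as $\e^{2-\sigma}$. We prove convergence to the incompressible Euler equations for every $C^2$ initial vorticity, of arbitrary sign, if the initial energy is minimal to leading order. Vortices may collide, annihilate and be created. For $n\ll|\ln\e|$ we also obtain Delort's weak solutions from positive vortex sheet data. Without damping, the same results hold under an explicit bound on sound waves. The main new tool is a stability estimate for the Euler equations among signed measures, in which the total variation of the vorticity replaces the energy.
\end{abstract}

\maketitle

\section{introduction}

This paper concerns the limit $\e\to0$ of the Gross-Pitaevskii equation with a small damping coefficient $\alpha\ge0$,
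\begin{equation}\label{gp}
4\pi n\,(\alpha-i)\,\p_tu=\Delta_Au+\frac1{\e^2}\,u\,(1-|u|^2)
\qquad\mbox{on }[0,T]\times\T ,
\end{equation}
when the number of vortices, which is of the order of the integer $n$, diverges. The expected limit is the incompressible Euler system
\begin{equation}\label{euler}
\p_t\omega+v\cdot\nabla\omega=0,\qquad v=K*\omega .
\end{equation}
Here $\T=\R^2/\Z^2$ and $K=\nabla^\perp G$, where $G$ has mean zero and $\Delta G=\delta_0-1$. The factor $4\pi n$ selects the time scale on which the vortices move with speed of order one. The total degree $D\in\Z$ of $u$ is prescribed by setting $A(x)=\pi Dx^\perp$, $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A\cdot\nabla_A$, and requiring
\begin{equation}\label{bc}
u(x+k)=e^{i\pi D\,k^\perp\cdot x}\,u(x)\qquad\mbox{for }k=(1,0),(0,1).
\end{equation}
If $D=0$, then $A=0$ and $u$ is periodic. The case $D\ne0$ describes a condensate in a rotating frame.

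With $(a,b):=\operatorname{Re}(\bar ab)$, the energy, current, rescaled velocity and rescaled vorticity are the periodic quantities
\begin{gather*}
E_\e(u):=\int_{\T}e_\e(u),\qquad e_\e(u):=\frac12|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\e^2},\\
j:=(iu,\nabla_Au),\qquad v_\e:=\frac{j}{2\pi n},\qquad \omega_\e:=\curl v_\e+\frac Dn .
\end{gather*}
We measure vorticity in the weak norm
\[
\|\nu\|_*:=\sup\Big\{\int\phi\,d\nu\ :\ \|\phi\|_{C^2(\T)}\le1\Big\},
\]
and we write $L:=|\ln\e|$ throughout.

We consider smooth solutions $u=u_\e$ of \eqref{gp}, \eqref{bc}, with $n$, $D$ and $\alpha$ depending on $\e$. We assume that for some $M\ge1$, as $\e\to0$,
\begin{equation}\label{H1}
n\to\infty,\qquad n\le ML,\qquad \frac{\alpha L^2}{n}\to0,\qquad\int_{\T}v_\e(0)\to0,
\end{equation}
and that for some $\sigma\in(0,1)$,
\begin{equation}\label{H2}
\mbox{either}\quad\alpha\ge\e^{2-\sigma},\qquad\mbox{or}\quad\int_0^T\|\p_tu\|_{L^2}^2\,dt\le\e^{-2+\sigma}.
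\end{equation}
For instance, $\alpha=\e^\kappa$ is allowed for every $\kappa\in(0,2)$. Our main result is the following.

\begin{theorem}\label{T1}
Let $\omega_0\in C^2(\T)$ have arbitrary sign, and let $(\omega,v)$ be the classical solution of \eqref{euler} with initial vorticity $\omega_0$. Assume \eqref{H1}, \eqref{H2}, that $\|\omega_\e(0)-\omega_0\|_*\to0$, and that
\begin{equation}\label{T1.h}
E_\e(u_\e(0))\le\pi nL\,\|\omega_0\|_{L^1}+2\pi^2n^2\,\|v(0)\|_{L^2}^2+o(nL).
\end{equation}
Then
\[
\sup_{0\le t\le T}\|\omega_\e(t)-\omega(t)\|_*\to0,
\qquad v_\e\to v\ \mbox{ in }L^1((0,T)\times\T).
\]
\end{theorem}

The right-hand side of \eqref{T1.h} is the least energy compatible with the convergence of the data, up to $o(nL)$; compare \cite{JSo}. When $n\ll L$, the permitted error may be far larger than the whole kinetic energy of the flow. Nothing is assumed about the positions, degrees or profiles of individual vortices.

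The second result concerns rough data.

\begin{theorem}\label{T2}
Let $\omega_0$ be a probability measure in $H^{-1}(\T)$. Assume \eqref{H1}, \eqref{H2}, that $D=n$ and $n/L\to0$, that $\|\omega_\e(0)-\omega_0\|_*\to0$, and that
\begin{equation}\label{T2.h}
E_\e(u_\e(0))\le\pi nL+Mn^2 .
\end{equation}
Then every sequence $\e\to0$ has a subsequence along which
\[
\sup_{0\le t\le T}\|\omega_\e(t)-\omega(t)\|_*\to0,
\qquad v_\e\to K*\omega\ \mbox{ in }L^1((0,T)\times\T).
\]
Here $\omega$ is a weak solution of \eqref{euler} in the sense of \eqref{weak} below, $\omega(0)=\omega_0$, and the $\omega(t)$ are probability measures bounded in $H^{-1}$.
\end{theorem}

\begin{remark}
The damping serves only to remove sound, which vortices emit for example when they annihilate. Formally, a long sound wave of unit energy has $\|\p_tu\|_{L^2}\approx(n\e)^{-1}$ and decays at a rate $\approx\alpha/(n\e^2)$. Thus the exponent $2$ in \eqref{H2} is the threshold below which damping has no time to act. At $\alpha=\e^{2-\sigma}$, friction formally displaces an isolated vortex by much less than its core radius.

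We stress that for $\alpha=0$ both theorems are \emph{conditional} on the second alternative in \eqref{H2}, which we do not know how to verify for general data. In that case they say that the Euler limit can fail only if $\p_tu$ is essentially as large as it is in a sound wave.
\end{remark}

\subsection{earlier work}

For a fixed number of vortices with well-prepared data, the point vortex law was derived up to the first collision in \cite{CJ,LX,BJS,JSp1} when $\alpha=0$, and in \cite{KMMS,Mi} when $\alpha\approx1/L$. Damping of the form \eqref{gp} goes back to Pitaevskii \cite{Pi}.

Jerrard and Spirn \cite{JSp2} obtained the first hydrodynamic limit. They treat the undamped equation on $\R^2$, with positive vortices, vortex sheet data and $n\ll(\ln L)^{1/2}$. For random data with a Gaussian limit they reach $n\le L^{1/(5+\delta)}$. They point out that their method needs bounds on the distances between vortices that are not available for mixed signs. Serfaty \cite{Se1} proved convergence of the undamped equation to Lipschitz Euler flows of any sign for $L\ll n\ll1/\e$, where the energy of the cores is negligible. Hydrodynamic limits for dissipative equations are obtained in \cite{KS,Se1,DS}. In the range $n\lesssim L$ these require vorticity of one sign, and energy that is minimal up to an error of at most $o(n^2)$.

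Theorem \ref{T1} covers the range complementary to that of \cite{Se1}, with neither of these two restrictions. Theorem \ref{T2} is a periodic, weakly damped counterpart of the main theorem of \cite{JSp2}, with $n\ll(\ln L)^{1/2}$ replaced by $n\ll L$.

\subsection{signed measures and incompressible Euler}

For a Lipschitz vector field $Y$ and finite signed measures $\mu,\mu'$, let
\[
H_Y(\mu,\mu'):=\frac12\iint_{x\ne y}K(x-y)\cdot\big(Y(x)-Y(y)\big)\,d\mu(x)\,d\mu'(y).
\]
This is a symmetric bilinear form with a bounded kernel. We write $\|\mu\|$ for total variation. As in \cite{De,Sc1}, a \emph{weak solution} of \eqref{euler} is a bounded, weak-* continuous curve of signed measures such that
\begin{equation}\label{weak}
\int\phi\,d\mu(t)-\int\phi\,d\mu(0)=\int_0^tH_{\nabla\phi}(\mu(s),\mu(s))\,ds
\quad\mbox{for all }\phi\in C^2(\T).
\end{equation}
Theorem \ref{T1} rests on the inequality behind the next result.

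\begin{theorem}\label{T3}
Let $\omega$ be the classical solution of \eqref{euler} with data $\omega_0\in C^2(\T)$. There exists $C=C(\omega_0,T)$ such that every weak solution $\mu$ on $[0,T]$ satisfies
\[
\sup_{0\le t\le T}\|\mu(t)-\omega(t)\|_*\le C\|\mu(0)-\omega_0\|_*+C\sup_{0\le t\le T}\big(\|\mu(t)\|-\|\omega_0\|_{L^1}\big)_+^2 .
\]
\end{theorem}

In particular, $\omega$ is the only weak solution with data $\omega_0$ whose total variation never exceeds its initial value. Unlike the weak-strong uniqueness of \cite{BDS}, this needs no energy inequality, nor even finite energy. The last term cannot be dropped, since Bru\`e, Colombo and Kumar \cite{BCK} have constructed nonzero weak solutions with integrable vorticity and compact support in time.

\begin{remark}
If $\dot x_k=\sum_{l\ne k}\gamma_lK(x_k-x_l)$, then $\sum\gamma_k\delta_{x_k}$ is a weak solution. At a singular time it has a weak-* limit with fewer atoms and no greater total variation, from which the motion can be restarted. So Theorem \ref{T3} gives the mean-field limit, through collisions, for \emph{every} sequence of configurations with $\sum\gamma_k\delta_{x_k(0)}\rightharpoonup\omega_0$ and $\sum|\gamma_k|\to\|\omega_0\|_{L^1}$. For comparison, \cite{GHL} treats vortices placed on a grid, \cite{Sc2,Se2,Ro} rely on a sign condition and an energy bound, and \cite{FHM,Wy,FW} treat mixed signs with viscosity and random data.
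\end{remark}

The mechanism is as follows. A tight dipole with circulations $\pm m$ is almost invisible in the weak norm, but it carries a stress of order $m^2$. If the total variation cannot grow, such a dipole must be paid for by cancellation elsewhere. Near the zero set of a $C^2$ function, cancellation in a layer of width $\ell$ frees a mass of order $\ell^2$, at a cost of order $\ell^4$ in the weak norm. Hence $m^2\lesssim\|\mu-\omega\|_*$, which is exactly what Gr\"onwall's inequality needs. For \eqref{gp}, the energy of the cores is $\pi nL$ times the total variation of the vorticity, to leading order. The energy inequality therefore supplies the required bound.

\subsection{organization of this paper}

Section \ref{S.prelim} collects identities and elementary lemmas. The rest of the argument has three parts.
\begin{itemize}
\item In Section \ref{S.quad} we bound $H_Y(\mu-\omega,\mu-\omega)$ \emph{linearly} in $\|\mu-\omega\|_*$, using a Calder\'on-Zygmund decomposition, and we deduce Theorem \ref{T3}.
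\item In Section \ref{S.loc} we show that if $\p_tu$ is not too large, then the stress of $u$ is that of a sum of point vortices, however close together they are. The use of test functions adapted to the cores goes back to \cite{CJ}, and the analysis of the stress outside a small set to \cite{SS1}.
\item In Section \ref{S.cur} we show that the errors are small after integration in time. As in \cite{JSp1,JSp2}, the gradient part of the current is controlled through the continuity equation.
\end{itemize}
Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S.gron} and \ref{S.sheet}.

\section{preliminaries}\label{S.prelim}

\subsection{notation and parameters}

We write $\|\cdot\|_p$ for $L^p(\T)$ norms, $\bar g$ for the mean of $g$, $a^\perp=(-a_2,a_1)$, and $|x-y|$ for the distance on $\T$. The norm dual to $W^{1,\infty}$ is denoted $\|\cdot\|_{\Lip^*}$. It dominates $\|\cdot\|_*$. By mollification, test functions for $\|\cdot\|_*$ may be taken in $W^{2,\infty}$. The kernel $K$ is odd and harmonic away from $0$, and $|\nabla^kK(x)|\le C_k|x|^{-1-k}$.

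We set
\[
\lambda:=2\pi n,\qquad b:=D/n,\qquad\rho:=|u|^2,\qquad f:=\Delta_Au+\e^{-2}(1-\rho)u .
\]
In Theorems \ref{T1} and \ref{T2} we have $b=\int\omega_\e(0)\to\int\omega_0$, and the energy is nonincreasing by \eqref{energy} below. So after increasing $M$ we may assume that at all times
\begin{equation}\label{standing}
1\le n\le ML,\qquad|b|\le M,\qquad E_\e(u)\le MnL .
\end{equation}
Constants $C$ may depend on $M,\sigma,T$ and $\omega_0$. The symbol $o(1)$ denotes a quantity that tends to zero with $\e$, uniformly in time and over bounded sets of test functions.

Under \eqref{standing}, the function $q=|u|-1$ satisfies $\|q\|_2\le\|1-\rho\|_2\le C\e L$ and $\|q\|_{H^1}\le CL$. The Gagliardo-Nirenberg inequality gives $\|q\|_p\le C_p\e^{2/p}L$ for $2\le p<\infty$. Consequently
\begin{equation}\label{GN}
\|u\|_4\le C,\qquad\|1-\rho\|_p\le C_p\,\e^{2/p}L^2,\qquad\|(1-\rho)u\|_2\le C\e L^3 .
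\end{equation}
Since $\lambda\omega_\e=2(i\nabla_{A,1}u,\nabla_{A,2}u)+2\pi D(1-\rho)$, we also have
\begin{equation}\label{crude}
\|\omega_\e\|_1+\|v_\e\|_{4/3}\le CL .
\end{equation}
We will use the Hodge decomposition
\begin{equation}\label{hodge}
v_\e=\bar v_\e+\nabla\theta+K*\omega_\e,\qquad\bar\theta=0 .
\end{equation}

\subsection{conservation laws}

Let $\mathbb S(u)_{kl}:=(\nabla_{A,k}u,\nabla_{A,l}u)-e_\e(u)\delta_{kl}$. Because $[\nabla_{A,1},\nabla_{A,2}]=-2\pi iD$, every smooth $u$ satisfies
\begin{equation}\label{divS}
(f,\nabla_Au)=\dv\mathbb S(u)+2\pi D\,j^\perp .
\end{equation}
For a Lipschitz vector field $Y$ we define
\begin{equation}\label{N.def}
\calN_Y(u):=\frac1{\lambda^2}\int Y^\perp\cdot(f,\nabla_Au)
=-\frac1{\lambda^2}\int\nabla Y^\perp:\mathbb S(u)+b\int Y\cdot v_\e .
\end{equation}
Now let $u$ solve \eqref{gp}, which reads $2\lambda(\alpha-i)\p_tu=f$. Then
\begin{align}
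\frac d{dt}E_\e(u)&=-2\lambda\alpha\,\|\p_tu\|_2^2,\label{energy}\\
\dv v_\e&=2\alpha\,(iu,\p_tu)-\p_t\rho,\label{mass}\\
\lambda\,\p_tv_\e&=\nabla(iu,\p_tu)+2(i\p_tu,\nabla_Au).\label{mom}
\end{align}
By the equation, the last term equals $\lambda F-\lambda^{-1}(f,\nabla_Au)$, where
\[
F:=2\alpha\lambda^{-1}(\p_tu,\nabla_Au)
\]
is the friction force. Hence, for $\phi\in C^2(\T)$,
\begin{equation}\label{vort}
\frac d{dt}\int\phi\,\omega_\e=\calN_{\nabla\phi}(u)-\int\nabla^\perp\phi\cdot F,
\qquad\quad\frac d{dt}\bar v_\e=\bar F-b\,\bar v_\e^\perp .
\end{equation}

The classical analog of \eqref{N.def} is as follows. Let $S(w):=w\otimes w-\frac12|w|^2I$. If $\mu\in L^\infty$ and $w=c+K*\mu$ with $c\in\R^2$, then $\dv S(w)=(\mu-\bar\mu)w^\perp$, and so
\begin{equation}\label{stress}
H_Y(\mu,\mu)+\int c\cdot Y\,d\mu=-\int\nabla Y^\perp:S(w)+\bar\mu\int Y\cdot w .
\end{equation}
The identity also holds if $\mu$ is a finite sum of point masses and $Y$ is constant near each of them. To see this, spread each mass uniformly over a small disc, which does not change $w$ outside the discs, and let the radii tend to zero.

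\subsection{the weak norm}

The first lemma is a relative of Loeper's inequality \cite{Lo}.

\begin{lemma}\label{L.interp}
If $g\in L^\infty(\T)$, then $\|K*g\|_2^2\le C\|g\|_\infty\|g\|_*$.
\end{lemma}

\begin{proof}
We may assume that $g$ is smooth and nonzero. Let $h=G*g$, $a=2\|g\|_\infty$ and $s=1/(8a)$, so that $|\Delta h|\le a$. For $0<\tau\le2s$ define
\[
h_\tau(x):=\min_{y\in\R^2}\Big\{h(y)+\frac{|x-y|^2}{2\tau}\Big\}.
\]
At a minimizer $y$ we have $x=y+\tau\nabla h(y)$ and $I+\tau\nabla^2h(y)\ge0$. The determinant of this matrix is therefore at most $(1+\tau a/2)^2\le2$. Moreover $\p_\tau h_\tau(x)=-\frac12|\nabla h(y)|^2$ for a.e.\ $(x,\tau)$. The area formula gives $-\int\p_\tau h_\tau\,dx\le\|\nabla h\|_2^2$, and thus
\[
\int(h-h_{2s})\le2s\,\|\nabla h\|_2^2 .
\]
The Lasry-Lions regularization $\phi(x):=\max_y\{h_{2s}(y)-|x-y|^2/(2s)\}$ is periodic and satisfies $h_{2s}\le\phi\le h$ and $\|\nabla^2\phi\|_\infty\le C/s$, see \cite{LL}. Hence
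\[
\|\nabla h\|_2^2=-\int g\,(\phi-\bar\phi)-\int(g-\bar g)(h-\phi)\le Ca\|g\|_*+\tfrac14\|\nabla h\|_2^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{L.cal}
Let $\|\omega\|_{C^2}\le M$ and $0<\ell\le1$. There is a smooth function $\chi$, with $|\chi|\le1$ and $|\nabla^k\chi|\le C\ell^{-k}$ for $k=1,2$, such that every signed measure $\mu$ satisfies
\begin{equation}\label{cal1}
\int\chi\,d\mu\ge\|\omega\|_1-C\ell^2-C\ell^{-2}\|\mu-\omega\|_* .
\end{equation}
In particular,
\begin{equation}\label{cal2}
\|\mu\|\ge\|\omega\|_1-C\|\mu-\omega\|_*^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi=\varphi_\ell*\operatorname{sign}\omega$, where $\varphi_\ell\ge0$ is an even mollifier at scale $\ell$. Then $\|\omega\|_1-\int\chi\omega\le\|\omega-\varphi_\ell*\omega\|_1\le C\ell^2$, which gives \eqref{cal1}. For \eqref{cal2}, choose $\ell=\|\mu-\omega\|_*^{1/4}$ if this lies in $(0,1]$. The other cases are trivial.
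\end{proof}

For $\omega_0\in C^2$ the solution of \eqref{euler} is global, $\omega$ and $v$ belong to $C([0,T];C^2)$, and $\|\omega(t)\|_1$ and $\|v(t)\|_2$ are conserved; see \cite{MB}. For any signed measure $\nu$, an integration by parts shows that
\begin{equation}\label{A.def}
2H_{\nabla\phi}(\omega,\nu)=\int\calA\phi\,d\nu,\qquad
\calA\phi:=v\cdot\nabla\phi-G*(\nabla^\perp\omega\cdot\nabla\phi).
\end{equation}

\begin{lemma}\label{L.adj}
For $t_0\le T$ and $\|\phi_0\|_{C^2}\le1$, the problem $\p_t\phi+\calA\phi=0$, $\phi(t_0)=\phi_0$ has a solution $\phi\in C([0,t_0];C^2)$ with $\|\phi(t)\|_{C^2}+\|\calA\phi(t)\|_{C^1}\le C$.
\end{lemma}

\begin{proof}
Composition with the flow of $v$ is bounded on $C^2$. So is the map $\phi\mapsto G*(\nabla^\perp\omega\cdot\nabla\phi)$, because convolution with $G$ maps $C^1$ into $C^2$. Duhamel's formula along the flow can thus be solved by iteration.
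\end{proof}

\subsection{vortex balls}

Two closed discs that meet are contained in a disc whose radius is the sum of their radii. By repeated merging, any finite family of discs of total radius at most $\frac1{10}$ is covered by a disjoint family with the same total radius. The next lemma is the construction of Jerrard \cite{Je} and Sandier \cite{Sa}; see also \cite[Chapter 4]{SS2}.

\begin{lemma}\label{L.balls}
Let $\calB_{r_0}$ be a finite family of disjoint closed discs of total radius $r_0>0$, outside whose interiors $u$ does not vanish. For $r_0\le s\le\frac1{10}$ there are families $\calB_s$ of disjoint closed discs of total radius $s$, with increasing unions $V_s$ and nonincreasing cardinality, with the following properties. If $d_B:=\deg(u,\p B)$, then $\sum_{B\in\calB_s}d_B=D$, the function $d(s):=\sum_{B\in\calB_s}|d_B|$ is nonincreasing, and
\begin{equation}\label{balls}
\frac12\int_{V_s\setminus V_{r_0}}\Big|\frac j\rho\Big|^2\ \ge\ \pi\int_{r_0}^sd(s')\,\big(1-2\pi|D|s'^2\big)\,\frac{ds'}{s'} .
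\end{equation}
\end{lemma}

\begin{proof}
Dilate all discs about their centers by a common factor, merging them whenever they meet. Degrees add under merging. On a disc $B$ of radius $a\le s'$, the circulation of $j/\rho$ around $\p B$ is $2\pi d_B-2\pi D|B|$. Since $\curl(j/\rho)=-2\pi D$ outside the discs, Stokes' theorem gives $\sum d_B=D$. By Cauchy-Schwarz,
\[
\frac12\int_{\p B}\Big|\frac j\rho\Big|^2\ge\frac\pi a\,(d_B-\pi Da^2)^2\ge\frac{\pi|d_B|}a\,\big(1-2\pi|D|s'^2\big).
\]
Between mergers $da/a=ds'/s'$, and \eqref{balls} follows.
\end{proof}

The following classical device makes test functions constant on a family of discs. The discs need not be separated, or even disjoint.

\begin{lemma}\label{L.P}
Given finitely many discs of total radius $s\le\frac1{10}$, there is a Lipschitz map $P:\T\to\T$ that is constant on each disc, such that $|P(x)-x|\le Cs$ and $\nabla P$ is diagonal with entries in $[0,1+Cs]$.
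\end{lemma}

\begin{proof}
Let $I_k\subset\R$ be the periodic set obtained by projecting the discs onto the $k$th axis. It has measure $a_k\le2s$ per period. Take $P_k(x)=(1-a_k)^{-1}\int_0^{x_k}\chara_{\R\setminus I_k}$.
\end{proof}

\section{A linear bound on the quadratic term}\label{S.quad}

\begin{proposition}\label{P.quad}
Let $\|\omega\|_{C^2}\le M$. For every finite signed measure $\mu$ and every Lipschitz vector field $Y$,
\[
|H_Y(\mu-\omega,\mu-\omega)|\le C(M)\,\Lip(Y)\Big[\|\mu-\omega\|_*+\big(\|\mu\|-\|\omega\|_1\big)_+^2\Big].
\]
\end{proposition}

\begin{proof}
We may assume that $\Lip(Y)\le1$ and $Y(0)=0$. Write $\nu=\mu-\omega$ and $m=(\|\mu\|-\|\omega\|_1)_+$, and define $\ell$ by
\[
\ell^4:=\|\nu\|_*+m^2 .
\]
We must show that $|H_Y(\nu,\nu)|\le C\ell^4$. Since $|H_Y(\nu,\nu)|\le C\|\nu\|^2\le C(2M+m)^2$, we may assume that $0<\ell<\frac1{100}$.

1. Let $\chi$ be given by Lemma \ref{L.cal}. The measure $\mu^\sharp:=|\mu|-\chi\mu$ is nonnegative, and \eqref{cal1} yields
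\begin{equation}\label{wrong}
\|\mu^\sharp\|\le m+C\ell^2\le C\ell^2 .
\end{equation}
For a half-open dyadic square $Q$ with side $\ell_Q$ and center $x_Q$, choose a smooth $\zeta_Q$ with $\chara_Q\le\zeta_Q\le\chara_{3Q}$ and $|\nabla^k\zeta_Q|\le C\ell_Q^{-k}$. If $\ell_Q\ge\frac12$ we take $\zeta_Q=1$ and $3Q=\T$. Since $|\mu|=\chi\nu+\chi\omega+\mu^\sharp$,
\begin{equation}\label{test}
|\mu|(Q)\le\int\zeta_Q\chi\,d\nu+9M|Q|+\mu^\sharp(3Q).
\end{equation}
If $\ell_Q\ge\ell$, then $\|\zeta_Q\chi\|_{C^2}\le C\ell^{-2}$, so \eqref{wrong} and \eqref{test} give $|\mu|(Q)\le C_1|Q|$.

Set $\Lambda:=C_1+9M+1$, and let $\calF$ be the family of maximal dyadic squares with $|\mu|(Q)>\Lambda|Q|$. These squares are disjoint, and they satisfy $\ell_Q<\ell$ and $|\mu|(Q)\le4\Lambda|Q|$. Outside their union, $|\mu|\le\Lambda\,dx$.

2. We claim that
\begin{equation}\label{packing}
\sum_{Q\in\calF}|Q|^2\le C\ell^4 .
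\end{equation}
List $\calF$ as $Q_1,Q_2,\dots$ in order of nonincreasing size. Select a square if its triple is disjoint from the triples of all squares selected before it, and call the selected family $\calF'$. Every $Q\in\calF$ lies in $7Q'$ for some $Q'\in\calF'$ with $|Q'|\ge|Q|$. Hence $\sum_{\calF}|Q|^2\le49\sum_{\calF'}|Q|^2$.

For $Q\in\calF'$, the functions $|Q|\zeta_Q\chi$ have disjoint supports. They are bounded in $C^2$, because $\ell_Q<\ell$. We multiply \eqref{test} by $|Q|$ and sum over any finite subset of $\calF'$, obtaining
\[
(\Lambda-9M)\sum|Q|^2\le C\|\nu\|_*+\ell^2\|\mu^\sharp\|\le C\ell^4 .
\]
This proves \eqref{packing}.

3. For $Q\in\calF$, let $p_Q$ be the polynomial of degree at most two such that $\xi_Q:=\chara_Q\mu-\chara_Qp_Q\,dx$ annihilates all polynomials of degree at most two. By scaling, $|p_Q|\le C$ on $Q$, and so $\|\xi_Q\|\le C|Q|$. Write
\[
\nu=g+\xi,\qquad\xi:=\sum_{Q\in\calF}\xi_Q .
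\]
The series converges in total variation, and $g$ is a function with $\|g\|_\infty\le C$. Taylor's theorem gives $\|\xi_Q\|_*\le C|Q|^2$. Thus $\|g\|_*\le C\ell^4$ by \eqref{packing}, and Lemma \ref{L.interp} implies
\begin{equation}\label{wL2}
\|K*g\|_2\le C\ell^2 .
\end{equation}
From \eqref{stress} we deduce that
\begin{equation}\label{gg}
|H_Y(g,g)|\le C\|K*g\|_2^2+C|\bar g|\,\|K*g\|_2\le C\ell^4 .
\end{equation}

4. The vanishing moments of $\xi_Q$ imply that
\begin{equation}\label{decay}
|K*\xi_Q(y)|\le C|Q|\,\ell_Q^3\,|y-x_Q|^{-4}\qquad\mbox{for }y\notin3Q .
\end{equation}
Let $\kappa$ be a measure carried by $\T\setminus3Q$, with $|\kappa|(B(x_Q,r))\le Cr^2$ for $r\ge\ell_Q$. We claim that
\begin{equation}\label{far}
|H_Y(\xi_Q,\kappa)|\le C|Q|\,\ell_Q\sup_Q|K*\kappa|+C|Q|^2 .
\end{equation}
Indeed, splitting $Y(x)-Y(y)$ at $Y(x_Q)$ gives
\[
2H_Y(\xi_Q,\kappa)=\int(Y-Y(x_Q))\cdot(K*\kappa)\,d\xi_Q+\int(Y-Y(x_Q))\cdot(K*\xi_Q)\,d\kappa .
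\]
The first integral is bounded by the first term in \eqref{far}. By \eqref{decay}, the second is at most $C|Q|\ell_Q^3\int|y-x_Q|^{-3}d|\kappa|\le C|Q|\ell_Q^2$.

5. We now estimate
\[
H_Y(\xi,\xi)=\sum_kH_Y\Big(\xi_{Q_k},\ \xi_{Q_k}+2\sum_{l>k}\xi_{Q_l}\Big).
\]
Fix $Q=Q_k$. The squares $Q_l$, $l\ge k$, that meet $3Q$ are contained in $3Q$. Their measures have total variation at most $C|Q|$, so they contribute at most $C|Q|^2$. Let $\kappa$ be the sum of the remaining $\xi_{Q_l}$. It satisfies the hypotheses of \eqref{far}. Applying \eqref{decay} to each $Q_l$, and using $\ell_{Q_l}\le\ell_Q$, we find for $x\in Q$ that
\[
|K*\kappa(x)|\le C\ell_Q^3\int_{\T\setminus3Q}|x-y|^{-4}\,dy\le C\ell_Q .
\]
Therefore $|H_Y(\xi,\xi)|\le C\sum|Q|^2\le C\ell^4$.

6. It remains to bound $H_Y(\xi,g)$. We have $|H_Y(\xi_Q,g\chara_{3Q})|\le C|Q|^2$. For $\kappa=g\chara_{\T\setminus3Q}$, the field $K*\kappa$ is harmonic in the interior of $3Q$, and it differs from $K*g$ by at most $C\ell_Q$. Writing $\mathcal M$ for the Hardy-Littlewood maximal operator, we deduce that
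\[
\sup_Q|K*\kappa|\le\frac C{|Q|}\int_{3Q}|K*\kappa|\le C\inf_Q\mathcal M(K*g)+C\ell_Q .
\]
So by \eqref{far} and Cauchy-Schwarz,
\begin{align*}
|H_Y(\xi,g)|&\le C\sum_Q\Big(\ell_Q\int_Q\mathcal M(K*g)+|Q|^2\Big)\\
&\le C\Big(\sum_Q|Q|^2\Big)^{1/2}\|K*g\|_2+C\sum_Q|Q|^2 .
\end{align*}
This is at most $C\ell^4$ by \eqref{packing} and \eqref{wL2}. Together with \eqref{gg} and Step 5, this completes the proof.
\end{proof}

\begin{proof}[proof of Theorem \ref{T3}]
By a Riemann sum argument, \eqref{weak} extends, with the additional term $\int_0^t\int\p_t\phi\,d\mu\,ds$, to the time-dependent functions $\phi$ of Lemma \ref{L.adj}. Let $\nu=\mu-\omega$, and subtract the identities for $\mu$ and $\omega$. By \eqref{A.def} the terms linear in $\nu$ cancel, leaving
\[
\int\phi_0\,d\nu(t_0)=\int\phi(0)\,d\nu(0)+\int_0^{t_0}H_{\nabla\phi(t)}(\nu(t),\nu(t))\,dt .
\]
We apply Proposition \ref{P.quad}, take the supremum over $\phi_0$, and use Gr\"onwall's inequality.
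\end{proof}

\section{Localization of the vorticity and of the stress}\label{S.loc}

The result of this section does not use the evolution equation. With $\theta$ as in \eqref{hodge}, set
\[
R(u):=|\bar v_\e|+(L/n)^{1/2}\|\nabla\theta\|_2+\|\nabla\theta\|_2^2 .
\]

\begin{proposition}\label{P.loc}
Fix $\beta\in(0,\frac17)$. Let $u$ be smooth and satisfy \eqref{bc}, \eqref{standing} and
\begin{equation}\label{good}
\|f\|_2\le\e^{-1+3\beta}.
\end{equation}
If $\e$ is small, there exist finite sums of point masses $\mu,\mu'$ with $\int d\mu=\int d\mu'=b$, and a set $V$ with $|V|\le\pi L^{-20}$, such that
\begin{gather}
\|\omega_\e-\mu\|_{\Lip^*}+\|\omega_\e-\mu'\|_{\Lip^*}=o(1),\label{loc1}\\
\int_Ve_\e(u)\ge(1-o(1))\,\pi nL\,\big(\beta\|\mu\|+(1-\beta)\|\mu'\|\big),\label{loc2}\\
\|v_\e-K*\mu\|_1\le CR(u)+o(1).\label{loc3}
\end{gather}
In particular $\|\mu\|+\|\mu'\|\le C$. Moreover, there is a map $P:\T\to\T$, with $\Lip(P)\le2$ and $\sup|P(x)-x|=o(1)$, such that
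\begin{equation}\label{loc4}
|\calN_Y(u)-H_{Y\circ P}(\mu,\mu)|\le\big(CR(u)+o(1)\big)\|Y\|_{W^{1,\infty}}
\end{equation}
for every Lipschitz vector field $Y$. Here $C$ and $o(1)$ may depend on $\beta$.
\end{proposition}

\begin{proof}
1. We first cover the set $Z:=\{\,|\,|u|-1|\ge L^{-10}\}$ by a bounded power of $L$ many small discs, in the manner of \cite{BBH}. By \eqref{good} and \eqref{GN}, $\|\Delta_Au\|_2\le C\e^{-1}L^3$. On bounded subsets of $\R^2$ we have $|A|\le CL$, so the local $H^1$ and $H^2$ norms of $u$ are at most $CL$ and $C\e^{-1}L^3$. Interpolation bounds the local $L^4$ norm of $\nabla u$ by $C\e^{-1/2}L^2$, and Morrey's inequality gives
\[
\big|\,|u(x)|-|u(y)|\,\big|\le CL^2\big(|x-y|/\e\big)^{1/2}.
\]
Thus, if $x\in Z$, then $|\,|u|-1|\ge\frac12L^{-10}$ on a disc of radius $c\e L^{-24}$ about $x$. This disc carries energy at least $cL^{-68}$. As $E_\e(u)\le CL^2$, an $\e$-separated subset of $Z$ has at most $CL^{70}$ points. So $Z$ is covered by $\lfloor L^{71}\rfloor$ discs of radius $\e$.

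2. We merge these discs and apply Lemma \ref{L.balls}. We will use the radii
\[
r_0=\lfloor L^{71}\rfloor\e,\qquad r_1=\e^{1-\beta},\qquad r=\e^{1-2\beta},\qquad r_2=L^{-10}.
\]
Let $a_B$ denote the center of $B$, and define
\[
\mu:=\frac1n\sum_{B\in\calB_{r_1}}d_B\delta_{a_B},\qquad
\mu':=\frac1n\sum_{B\in\calB_{r_2}}d_B\delta_{a_B},\qquad V:=V_{r_2}.
\]
Outside $V_{r_0}$ we have $|\nabla_Au|^2\ge\rho\,|j/\rho|^2$ and $\rho\ge1-2L^{-10}$. Also $d(s)\ge n\|\mu\|$ for $s\le r_1$, and $d(s)\ge n\|\mu'\|$ for $s\le r_2$. Since $\ln(r_1/r_0)=(\beta+o(1))L$ and $\ln(r_2/r_1)=(1-\beta+o(1))L$, inequality \eqref{balls} implies \eqref{loc2}.

3. We use a modified Jacobian, as in \cite{ABO}. Let $v'$ and $\omega'$ be the rescaled velocity and vorticity of the Lipschitz function $u/\max(|u|,\frac12)$, so that $v'=v_\e/\max(\rho,\frac14)$. Then $\omega'$ vanishes where $|u|>\frac12$, and $\lambda|\omega'|\le Ce_\e(u)$. By Stokes' theorem, $\int_B\omega'=d_B/n$ for every $B\in\calB_s$. Furthermore,
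\begin{equation}\label{vv}
\lambda\,|v_\e-v'|\le2\,|1-\rho|\,|\nabla_Au| .
\end{equation}
It follows that $\|\omega'\|_1\le CL$ and $\|v_\e-v'\|_1\le C\e L$. Hence the left-hand side of \eqref{loc1} is at most $C(\e+r_2)L$, which proves \eqref{loc1}.

4. Let $U$ be the union of the discs $B(a_B,r)$ for $B\in\calB_{r_1}$, and let $w:=\bar v_\e+K*\mu$. We claim that
\begin{equation}\label{outside}
\|v_\e-w\|_{L^2(\T\setminus U)}\le\|\nabla\theta\|_2+CL^{-9}.
\end{equation}
By \eqref{hodge},
\[
v_\e-w-\nabla\theta=K*\curl(v_\e-v')+K*(\omega'-\mu).
\]
The operator $K*\curl$ is bounded on $L^2$, and its kernel is $O(|x-y|^{-2})$. By \eqref{vv}, the part of $v_\e-v'$ outside $V_{r_1}$ has $L^2$ norm at most $CL^{-9}$. The part inside $V_{r_1}$ has $L^1$ norm at most $C\e L$, and it lies at distance at least $r/2$ from $\T\setminus U$. It therefore contributes at most $C\e L/r$ in $L^2(\T\setminus U)$. Finally, if $y\in B\in\calB_{r_1}$ and $x\notin U$, then
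\[
|K(x-y)-K(x-a_B)|\le Cr_1|x-a_B|^{-2}.
\]
So the last term contributes at most $Cr_1\|\omega'\|_1/r\le C\e^\beta L$. This proves \eqref{outside}.

Since $|U|\le\pi L^{71}r^2$, it follows from \eqref{crude} and $\|K*\mu\|_{4/3}\le C$ that $\int_U(|v_\e|+|w|)=o(1)$. Thus
\begin{equation}\label{L1}
\|v_\e-w\|_1\le\|\nabla\theta\|_2+o(1),
\end{equation}
which implies \eqref{loc3}.

5. Next we show that the modulus carries almost no energy outside $U$. Let $\zeta:=\min\{1,2\operatorname{dist}(\cdot,V_{r_1})/r\}$, which equals $1$ outside $U$. We multiply the identity
\[
\tfrac12\Delta\rho=|\nabla_Au|^2+(u,f)-\e^{-2}\rho(1-\rho)
\]
by $\zeta(1-\rho)$ and integrate, obtaining
\begin{multline*}
\int\zeta\Big(\frac12|\nabla\rho|^2+\frac{\rho(1-\rho)^2}{\e^2}\Big)\\
=\int\zeta(1-\rho)\big(|\nabla_Au|^2+(u,f)\big)+\frac12\int(1-\rho)\nabla\zeta\cdot\nabla\rho .
\end{multline*}
Outside $V_{r_1}$ we have $|1-\rho|\le3L^{-10}$. The right-hand side is therefore at most $CL^{-8}+C\e L\|f\|_2+C\e L^2/r$, and so
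\begin{equation}\label{modulus}
\int_{\T\setminus U}\Big(|\nabla|u||^2+\frac{(1-\rho)^2}{\e^2}\Big)=o(1).
\end{equation}

6. Let $P$ be given by Lemma \ref{L.P} for the discs that make up $U$, whose total radius is at most $L^{71}r$. Let $\|Y\|_{W^{1,\infty}}\le1$ and $\widetilde Y:=Y\circ P$. The first formula in \eqref{N.def} shows that
\[
|\calN_Y(u)-\calN_{\widetilde Y}(u)|\le CL^{71}r\,\|f\|_2\,\|\nabla_Au\|_2\le CL^{72}\e^\beta .
\]
The field $\widetilde Y$ is constant near every atom of $\mu$, and $\nabla\widetilde Y=0$ in $U$. Comparing the second formula in \eqref{N.def} with \eqref{stress}, and recalling that $\bar\mu=b$, we get
\[
|\calN_{\widetilde Y}(u)-H_{\widetilde Y}(\mu,\mu)|\le C\int_{\T\setminus U}\big|\lambda^{-2}\mathbb S(u)-S(w)\big|+C\|v_\e-w\|_1+C|\bar v_\e| .
\]
Outside $U$, put $z:=v_\e/|u|$. Then $\mathbb S(u)-\lambda^2S(z)$ is bounded pointwise by a constant times the integrand in \eqref{modulus}. We also have $\|z\|_{L^2(\T\setminus U)}\le C(L/n)^{1/2}$ and $|z-v_\e|\le L^{-10}|z|$. Hence \eqref{outside} gives $\|z-w\|_{L^2(\T\setminus U)}\le\|\nabla\theta\|_2+CL^{-9}$, and
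\[
\int_{\T\setminus U}|S(z)-S(w)|\le C\int_{\T\setminus U}|z-w|\,\big(|z|+|z-w|\big)\le CR(u)+o(1).
\]
Together with \eqref{L1}, these estimates prove \eqref{loc4}.
\end{proof}

\section{Bounds on the current}\label{S.cur}

From now on $u$ solves \eqref{gp}, and \eqref{H1}, \eqref{H2} and \eqref{standing} hold. By \eqref{energy},
\begin{equation}\label{diss}
\alpha\int_0^T\|\p_tu\|_2^2\,dt\le CL .
\end{equation}
So the first alternative in \eqref{H2} implies the second, with $\sigma/2$ in place of $\sigma$. We may therefore assume the second. We fix $\beta:=\sigma/7$, let $\calG\subset[0,T]$ be the set of times at which \eqref{good} holds, and define
\[
R_\e(t):=R(u(t))+\|F(t)\|_1+L\,\chara_{[0,T]\setminus\calG}(t).
\]

\begin{proposition}\label{P.cur}
We have $\int_0^TR_\e(t)\,dt\to0$ as $\e\to0$.
\end{proposition}

\begin{proof}
1. Since $\|f\|_2\le CL\|\p_tu\|_2$, Chebyshev's inequality gives
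\[
|[0,T]\setminus\calG|\le CL^2\e^{\sigma-6\beta}=CL^2\e^\beta .
\]

2. By Cauchy-Schwarz, \eqref{diss} and \eqref{standing},
\[
\int_0^T\|F\|_1\,dt\le\frac Cn\,(\alpha L)^{1/2}(nL)^{1/2}=C\Big(\frac{\alpha L^2}n\Big)^{1/2}\to0 .
\]
By \eqref{vort}, $|\bar v_\e(t)|\le|\bar v_\e(0)|+\int_0^T\|F\|_1\,dt$, which tends to zero.

3. We multiply \eqref{mass}, whose left-hand side is $\Delta\theta$, by $-\theta$ and integrate over $\T$. This gives
\[
\|\nabla\theta\|_2^2=-2\alpha\int\theta\,(iu,\p_tu)+\frac d{dt}\int\theta\,(\rho-1)-\int\p_t\theta\,(\rho-1).
\]
Since $\|\theta\|_4\le C\|\nabla\theta\|_2$ and $\|u\|_4\le C$, the first term is at most $\frac12\|\nabla\theta\|_2^2+C\alpha^2\|\p_tu\|_2^2$. Next, $\|\theta\|_2\le C\|v_\e\|_{4/3}\le CL$, so that $|\int\theta(\rho-1)|\le C\e L^2$ at all times.

For the last term, let $\psi:=G*\rho$. By \eqref{mom},
\begin{align*}
\int\p_t\theta\,(\rho-1)&=-\int\p_tv_\e\cdot\nabla\psi\\
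&=\frac1\lambda\int(iu,\p_tu)(\rho-\bar\rho)-\frac2\lambda\int(i\p_tu,\nabla_Au)\cdot\nabla\psi .
\end{align*}
From \eqref{GN} with $p=2/(1-\beta)$ we get $\|\nabla\psi\|_\infty\le C\|\rho-1\|_p\le C\e^{1-\beta}L^2$. Also $\|(\rho-\bar\rho)u\|_2\le C\e L^3$. The last term is thus bounded by $C\e^{1-\beta}L^3\|\p_tu\|_2$, whose time integral is at most $C\e^{\sigma/2-\beta}L^3$. Using \eqref{diss}, we conclude that
\[
\int_0^T\|\nabla\theta\|_2^2\,dt\le C\alpha L+C\e^\beta .
\]
By \eqref{H1}, the right-hand side tends to zero even after multiplication by $L/n\ge1/M$. This completes the proof.
\end{proof}

For $t\notin\calG$ we will use only the bounds
\begin{equation}\label{badtimes}
\|\omega_\e\|_1+\|v_\e\|_1\le CR_\e(t),\qquad|\calN_Y(u)|\le CR_\e(t)\|Y\|_{W^{1,\infty}},
\end{equation}
which follow from \eqref{crude} and \eqref{N.def}.

\section{Completion of the Gr\"onwall argument}\label{S.gron}

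\begin{proof}[proof of Theorem \ref{T1}]
Let $\eta(t):=\|\omega_\e(t)-\omega(t)\|_*$. In Steps 1 and 2 we fix $t\in\calG$ and take $\mu,\mu',V,P$ from Proposition \ref{P.loc}. Note that $\eta(t)\le C$, by \eqref{loc1}.

1. We claim that
\begin{equation}\label{excess}
\big(\|\mu\|-\|\omega\|_1\big)_+^2\le C\eta+o(1).
\end{equation}
We start from the pointwise inequality $\frac12|\nabla_Au|^2\ge\lambda^2(v_\e\cdot v-\frac12\rho|v|^2)$. By \eqref{crude}, $\int_V|v_\e|\le CL|V|^{1/4}=o(1)$. Since $G*\omega$ is bounded in $C^2$,
\[
\int v_\e\cdot v=-\int(G*\omega)\,\omega_\e\ge\|v\|_2^2-C\eta .
\]
It follows that
\[
\int_{\T\setminus V}e_\e(u)\ge\lambda^2\Big(\frac12\|v\|_2^2-C\eta-o(1)\Big).
\]
The quantities $\|v\|_2$ and $\|\omega\|_1$ are conserved, $E_\e$ does not increase, and $\lambda^2\le CnL$. So \eqref{T1.h} and \eqref{loc2} imply
\[
\beta\|\mu\|+(1-\beta)\|\mu'\|\le\|\omega\|_1+C\eta+o(1).
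\]
On the other hand, $\|\mu'\|\ge\|\omega\|_1-C\eta^{1/2}-o(1)$ by \eqref{cal2} and \eqref{loc1}. Thus $\|\mu\|\le\|\omega\|_1+C\eta^{1/2}+o(1)$, which is \eqref{excess}.

2. Let $\phi$ be as in Lemma \ref{L.adj}, and put $Y=\nabla\phi(t)$, $\widetilde Y=Y\circ P$ and $\nu=\mu-\omega$. Proposition \ref{P.quad}, \eqref{loc1} and \eqref{excess} give
\[
|H_{\widetilde Y}(\nu,\nu)|\le C\eta+o(1).
\]
Because $K\in L^1$ and $\omega\in L^\infty$, every measure $\kappa$ satisfies
\[
|H_{\widetilde Y-Y}(\omega,\kappa)|\le C\|\widetilde Y-Y\|_\infty\|\kappa\|=o(1)\|\kappa\| .
\]
We expand $H_{\widetilde Y}(\mu,\mu)$ around $\omega$ and use \eqref{A.def}. Since $\calA\phi$ is bounded in $C^1$, \eqref{loc1} allows us to replace $\mu$ by $\omega_\e$ in the linear term. In view of \eqref{loc4}, we obtain
\begin{equation}\label{key}
\Big|\calN_{\nabla\phi}(u)-H_{\nabla\phi}(\omega,\omega)-\int\calA\phi\,(\omega_\e-\omega)\Big|\le C\eta+CR_\e+o(1).
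\end{equation}

3. By \eqref{badtimes}, inequality \eqref{key} also holds for $t\notin\calG$. From \eqref{vort}, \eqref{euler} and $\p_t\phi=-\calA\phi$ we deduce that
\[
\Big|\frac d{dt}\int\phi\,(\omega_\e-\omega)\Big|\le C\eta+CR_\e+o(1)\qquad\mbox{on }[0,t_0].
\]
We integrate, take the supremum over $\phi_0$, and use Proposition \ref{P.cur}. This yields
\[
\eta(t_0)\le C\eta(0)+C\int_0^{t_0}\eta\,dt+o(1)\qquad\mbox{for }0\le t_0\le T .
\]
Gr\"onwall's inequality now shows that $\sup_{[0,T]}\eta\to0$.

4. Convolution with $K$ is compact from measures to $L^1$. Hence $\|K*(\mu-\omega)\|_1\to0$, uniformly for $t\in\calG$. By \eqref{loc3} and \eqref{badtimes}, $\|v_\e(t)-v(t)\|_1\le CR_\e(t)+o(1)$ for all $t$, and the convergence of $v_\e$ follows from Proposition \ref{P.cur}.
\end{proof}

\section{vortex sheets}\label{S.sheet}

For Theorem \ref{T2} we must exclude concentration of the vorticity. This requires a lower bound for the energy that is accurate to order $n^2$. We obtain it by integrating over the level sets of $|u|$, following Sandier \cite{Sa}.

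\begin{lemma}\label{L.lower}
Assume \eqref{standing}, with $D=n\to\infty$. Suppose that $\|\omega_\e-\mu\|_{\Lip^*}=o(1)$ for measures $\mu$ with $\|\mu\|\le C$. Then, for each fixed $\psi\in C^2(\T)$,
\[
E_\e(u)\ge\pi nL+\lambda^2\big(I-o(1)\big),\qquad I:=\int\psi\,d\mu-\int\psi\,dx-\frac12\|\nabla\psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
For $0<\tau<1$, let $l(\tau)$ be the length of $\{|u|=\tau\}$, and define
\[
\Theta(\tau):=\frac12\int_{\{|u|>\tau\}}\Big|\frac j\rho\Big|^2+\frac{(1-\tau)\,l(\tau)}{2\e}.
\]
Where $u\ne0$ we have $e_\e(u)\ge\frac12\rho\,|j/\rho|^2+\frac1{2\e}|1-\rho|\,|\nabla|u||$. Fubini's theorem and the coarea formula therefore give
\begin{equation}\label{levels}
E_\e(u)\ge\int_0^12\tau\,\Theta(\tau)\,d\tau .
\end{equation}
Put $s=n^{-2}$. We claim that for every regular value $\tau\in(\e^{1/2},1-\e^{1/2})$ of $|u|$,
\begin{equation}\label{Theta}
\Theta(\tau)\ge\pi n\ln\frac{(1-\tau)s}{2\pi n\e}+\lambda^2\big(I-o(1)\big),
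\end{equation}
uniformly in $\tau$. Inserting this in \eqref{levels} proves the lemma, since $n\ln n=o(n^2)$.

If $l(\tau)\ge s$, then $\Theta(\tau)\ge\frac12\e^{-1/2}s$, and \eqref{Theta} is clear. Otherwise, the level set is a finite union of short closed curves. It is nonempty, because $D\ne0$ forces $u$ to vanish somewhere, while $|\{|u|\le\tau\}|\le C\e L^2$. We cover it by disjoint discs of total radius $l(\tau)$. The complement of these discs is connected and has area at least $\frac12$, so $|u|>\tau$ there.

We grow the discs to total radius $s$. Since $d(\cdot)\ge n$, Lemma \ref{L.balls} shows that the region swept out contributes at least $\pi n\ln(s/l(\tau))-C$ to $\Theta(\tau)$. Minimizing over $l$, we see that
\[
\pi n\ln\frac sl+\frac{(1-\tau)\,l}{2\e}\ge\pi n\ln\frac{(1-\tau)s}{2\pi n\e}\qquad\mbox{for all }l>0 .
\]

It remains to bound the contribution of $\T\setminus V_s$. Let $P$ be given by Lemma \ref{L.P} for $\calB_s$, and let $X:=-\nabla^\perp(\psi\circ P)$. Then $X=0$ on $V_s$, and $\|X\|_2^2\le\|\nabla\psi\|_2^2+o(1)$. Outside $V_s$ we have $|j/\rho-j|\le\tau^{-1}|1-\rho|\,|\nabla_Au|$, whose integral is at most $C\e^{1/2}L^2$. Hence
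\[
\frac12\int_{\T\setminus V_s}\Big|\frac j\rho\Big|^2\ge\lambda^2\Big(\int v_\e\cdot X-\frac12\|X\|_2^2-o(1)\Big).
\]
Finally,
\[
\int v_\e\cdot X=\int(\psi\circ P)(\omega_\e-1)=\int\psi\,d\mu-\int\psi\,dx+o(1),
\]
and \eqref{Theta} follows.
\end{proof}

\begin{proof}[proof of Theorem \ref{T2}]
1. For $t\in\calG$, let $\mu_\e(t)$ and $P_\e(t)$ be given by Proposition \ref{P.loc}. From \eqref{vort}, \eqref{loc4} and \eqref{badtimes} we have
\begin{equation}\label{dominated}
|\calN_{\nabla\phi}(u(t))|+\Big|\frac d{dt}\int\phi\,\omega_\e\Big|\le C\big(1+R_\e(t)\big)\|\phi\|_{C^2}.
\end{equation}
Thus $\|\omega_\e(t)-\omega_\e(t')\|_*\le C|t-t'|+o(1)$. Every time is within $o(1)$ of $\calG$, and bounded sets of measures are precompact for $\|\cdot\|_*$. By \eqref{loc1} and the Arzel\`a-Ascoli argument, a subsequence of $\omega_\e$ converges uniformly in $\|\cdot\|_*$ to a bounded, weak-* continuous curve of measures $\omega$, with $\omega(0)=\omega_0$.

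By Proposition \ref{P.cur}, we may pass to a further subsequence so that $R_\e(t)\to0$ for a.e.\ $t$. Fix such a time $t$. It belongs to $\calG$ for all small $\e$.

2. Since $n\ll L$, assumption \eqref{T2.h} and \eqref{loc2} give $\beta\|\mu\|+(1-\beta)\|\mu'\|\le1+o(1)$. Both measures have integral $1$. So $\|\mu_\e(t)\|\to1$, and the negative part of $\mu_\e(t)$ tends to zero. Therefore $\omega(t)$ is a probability measure, and both $\mu_\e(t)$ and $|\mu_\e(t)|$ converge weak-* to it.

By Lemma \ref{L.lower} and \eqref{T2.h},
\[
\int\psi\,d\omega(t)-\int\psi\,dx-\frac12\|\nabla\psi\|_2^2\le\frac M{4\pi^2}\qquad\mbox{for all }\psi\in C^2(\T).
\]
Thus $\omega(t)$ is bounded in $H^{-1}$. Being nonnegative, it has no atoms. These properties extend to all $t$ by weak-* continuity.

3. We now pass to the limit as in \cite{De,Sc1}. Let $\phi\in C^2$. The kernels of the forms $H_{\nabla\phi\circ P_\e}$ are uniformly bounded. Away from any neighborhood of the diagonal, they converge uniformly to the kernel of $H_{\nabla\phi}$. The measures $|\mu_\e|\otimes|\mu_\e|$ converge to $\omega\otimes\omega$, which does not charge the diagonal. Hence, by \eqref{loc4},
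\[
\calN_{\nabla\phi}(u(t))\to H_{\nabla\phi}(\omega(t),\omega(t))\qquad\mbox{for a.e.\ }t .
\]
By \eqref{dominated} and Proposition \ref{P.cur}, the convergence also holds in $L^1(0,T)$. Integrating \eqref{vort} in time, we obtain \eqref{weak}. The convergence of $v_\e$ follows as in Step 4 of the proof of Theorem \ref{T1}.
\end{proof}

\end{document}
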